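\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand\sO{{\cal O}}
\newcommand\sC{{\cal C}}
\newcommand\sD{{\cal D}}
\newcommand\sF{{\cal F}}
\newcommand\sG{{\cal G}}
\newcommand\sL{{\cal L}}
\newcommand\sP{{\cal P}}
\newcommand\sT{{\cal T}}
\newcommand\sV{{\cal V}}
\newcommand\bC{{\mathbb C}}
\newcommand\bG{{\mathbb G}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\fg{{\mathfrak g}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}

\newcommand\proof{{\noindent\bf Proof.\ }}
\newcommand\qed{{\hspace*{\fill}Q.E.D.\vskip12pt plus 1pt}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{setup}[theorem]{Setup}
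\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Bad anticanonical bundles: half dimension or algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace*{-0.5in}\section*{Introduction}

Projective manifolds $X$ with $-K_X$ nef generalise both Fano and Calabi--Yau manifolds. By Cao and H\"oring \cite{CH19}, the universal cover of $X$ is the product of a vector space, a manifold with trivial canonical bundle and a rationally connected manifold. The last factor is hard to describe because $-K_X$ can be {\it bad}: its Iitaka dimension can be smaller than its numerical dimension $\nu$. For the canonical bundle this is ruled out by the abundance conjecture, a proof of which is given in the preprint \cite{OA26a}.

Bauer and Peternell \cite{BP04} studied this phenomenon by means of the nef reduction \cite{8aut}. The critical case is that $-K_X$ is not big, but has positive degree on all curves through a very general point. In dimension 2 this happens for $\bP_2$ blown up in nine very general points and for some elliptic ruled surfaces. A rationally connected threefold of this kind is covered by a pencil of surfaces on which $-K_X$ has numerical dimension 1; see \cite[sect.\ 7]{BP04}, corrected and continued by Xie \cite{Xi20,Xi23}. In higher dimensions there are nonvanishing theorems \cite{LMPTX,OA26b}, but we know of no description of the bad case. Its absence is pointed out in \cite{CH17}.

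Our aim is to find the primitive sources of badness in every dimension. The {\it slope} of a subvariety $V$ is $\nu(-K_X|V)/\dim V$. We call $-K_X$ {\it stable} if $0<\nu<\dim X$ and all proper subvarieties through a very general point have larger slope than $X$. The main result (Theorem 6.1) is this:
\begin{quote}
{\it If $-K_X$ is nef and stable, then either $\dim X=2\nu$, or $X$ is a compactification of a commutative algebraic group and $q(X)=\dim X-\nu$.}
\end{quote}
So on a rationally connected manifold, a stable anticanonical bundle has numerical dimension exactly half the dimension.

Without any stability assumption we obtain the following (Theorem 6.2):
\begin{quote}
{\it If $-K_X$ is nef, then the least slope of a subvariety through a very general point is $0$, $\frac12$ or $1$, unless $X$ is covered by subvarieties of that slope which are birational to finite quotients of commutative algebraic groups.}
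\end{quote}
Slope 0 means that the nef reduction has positive dimensional fibres, and slope 1 means that $-K_X$ is big. The least slope is also the exponent of growth in $t$ of the Seshadri constant of $A-tK_X$, with $A$ ample. The fibrations on threefolds found in \cite{BP04} have analogues in every odd prime dimension (Corollary 6.3).

Both theorems come from a statement on arbitrary nef line bundles $L$, Theorem 2.1. Its proof has three ingredients:
\begin{itemize}
\item the polarisations $h=t^{-\nu/n}(A+tL)$, where $n=\dim X$; their volumes stay bounded as $t\to\infty$;
\item the second Chern class;
\item zero estimates near the diagonal of $X\times X$.
\end{itemize}
On the birational model constructed in sect.\ 2, we show that $c_2\cdot h^{n-2}$ is bounded for the logarithmic cotangent sheaf. This number is $t^{2\nu/n}$ times a Laurent polynomial in $t$. So it tends to zero unless $n=2\nu$, and this is the origin of the number $\frac12$. If it tends to zero, the cotangent sheaf is asymptotically flat (sect.\ 3). It then becomes trivial on a finite cover of an open set (sect.\ 4), and the resulting vector fields integrate to an algebraic group (sect.\ 5).

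Several ideas are borrowed. Polarisations of fixed volume, together with a determinant on a $\bP_1$-bundle over $X\times X$ which vanishes too much along the diagonal, are the core of the nonvanishing proof in \cite{OA26a}. The Wronskian form of that argument is due to Cao and P\u aun \cite{CaP26}. In sect.\ 4 we carry it over to flag bundles. Differentiation in a parameter comes from \cite{EKL95}, and weighted zero estimates from transcendence theory. Our holonomy group is a variant of that of \cite{BK08}. The principle that positivity and semistability force flatness appears in \cite{HP19}. No result of \cite{OA26a,OA26b} is used.

We do not classify the half-dimensional case. The surface examples suggest that it consists of compactifications of holomorphic symplectic varieties, but this remains open.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Preliminaries}

We work over $\bC$. A subvariety is {\it moving} if it passes through a very general point. It then belongs to a covering family whose members have the same intersection numbers. An open set is {\it big} if its complement has codimension at least 2. Tensor operations and pull-backs of sheaves are reflexive, and pull-backs of divisors are often omitted from the notation. A $\bQ$-twisted bundle is written $E\langle D\rangle$.

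We write $D\le D'$ if $D'-D$ is pseudo-effective, and $a\lesssim b$ if $a$ is at most a constant times $b$. The {\it width} $\wid(D)$ of a big $\bQ$-divisor is the supremum of the multiplicities, at a very general point, of the effective $\bQ$-divisors $\bQ$-linearly equivalent to $D$. It is a numerical invariant and is monotone in $D$.

\begin{definition}
Let $L$ be a nef line bundle on a projective variety $X$ of dimension $n$. Put $\nu=\nu(L)$ and $\nu(V)=\nu(L|V)$.
\begin{enumerate}
\item The slope of a positive dimensional subvariety $V$ is $\nu(V)/\dim V$. The least slope of a moving subvariety is denoted by $\alpha_{\min}(L)$.
\item $L$ is stable if $0<\nu<n$ and every moving $V$ with $0<\dim V<n$ has slope $>\nu/n$.
\item A prime divisor $N$ is null if $\nu(N)<\nu$.
\end{enumerate}
\end{definition}

Stability is preserved by generically finite pull-back. The parameter $t$ will run through $n!$-th powers, so that $t^\alpha$ is an integer for every slope $\alpha$. We use the following known results.

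\begin{theorem} Let $X$ be a normal projective variety of dimension $n$.
\begin{enumerate}
\item {\rm\cite[3.1]{EKL95}} Let $h$ be an ample $\bQ$-divisor with $h^{\dim V}\cdot V\ge1$ for all moving $V$. Then the Seshadri constant $\eps(h,x)$ at a very general point is at least $1/n$.
\item {\rm\cite[3.3]{La04b}} Let $H$ be very ample, and let $\sG$ be torsion free of rank $r$ with $\mu_{\max}(\sG)\le \mu H^n$, where $\mu\ge0$. Then
$$h^0(\sG)\le rH^n\binom{\mu+\ln(r+1)+n}{n}.$$
\item {\rm\cite[1.3]{CP19}} Let $(X,D)$ be log canonical, and let $H$ be an ample $\bQ$-divisor with $K_X+D+H$ pseudo-effective. Let $\beta$ be a product of $n-1$ nef classes. Then every quotient of the orbifold cotangent sheaf of $(X,D)$ has $\beta$-degree at least $-H\cdot\beta$.
\end{enumerate}
\end{theorem}

In (3) degrees on an adapted cover are divided by the degree of the cover. The statement follows from the cited theorem on a log resolution, after adding to $D$ a general $\bQ$-divisor equivalent to $H$. We use (2) asymptotically. If the rank of $\sG_m$ grows polynomially and $\mu_{\max}(\sG_m)\le xmh^n$ with respect to $h$, then
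$$h^0(\sG_m)\le{\rm rk}\,\sG_m\cdot(x^n+o(1))\,m^nh^n/n!\qquad(m\to\infty).$$

\begin{lemma} Let $L$ and $M$ be nef on a projective manifold of dimension $n$, with $\nu=\nu(L)<n$.
\begin{enumerate}
\item If $M\cdot L^\nu\cdot A^{n-\nu-1}=0$ for some nef and big $A$, then $M\le cL$ for some $c>0$.
\item If $\nu(L+M)=\nu$, then $L$ and $L+M$ have the same null divisors.
\end{enumerate}
\end{lemma}

\proof (1) We have $M\cdot(A+tL)^{n-1}\lesssim t^{-1}(A+tL)^n$. By Siu's inequality \cite[2.2.15]{Laz04}, $A+tL-c'tM$ is big for a fixed $c'>0$. Let $t\to\infty$.

(2) Let $A$ be ample and $L'=L+M$. For $0\le j<\nu$ consider the form
$$(x,y)\mapsto x\cdot y\cdot L^jL'^{\,\nu-j-1}A^{n-\nu-1}.$$
It vanishes on the span of $L$ and $L'$, and both classes pair positively with $A$. By the Hodge index theorem, $L-cL'$ lies in its kernel for some $c>0$. Hence all curve classes $L^jL'^{\,\nu-j}A^{n-\nu-1}$ are positively proportional. \qed

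\begin{lemma} Let $W$ be a projective manifold of dimension $d$ with a foliation $\sF$, and let $a\ge b>0$. At a general point $p$ choose coordinates $(x,y)$ in which the leaves are $y={\rm const}$. Let $\ord_p$ be the vanishing order which gives weight $1/a$ to the $x_i$ and $1/b$ to the $y_j$.

Let $D$ be big, and suppose that for very general $p$ some non-zero section of some $mD$ has $\ord_p\ge m$. Then there is a moving subvariety $V$ of codimension $k\ge1$ such that
$$b^k\,\theta^{d-k}\cdot V\lesssim\vol(D)$$
for all nef classes $\theta\le D$ on birational models of $W$. Moreover, either $V$ contains the germ of the leaf through a very general point, or
$$ab^{k-1}\,\theta^{d-k}\cdot V\lesssim\vol(D).$$
The constants depend only on $d$. In particular the first inequality holds for some $V$ whenever $b<\wid(D)$.
\end{lemma}

\proof By countability one $m$ works for general $p$. So the sections form a family $s(p,z)$ on $W^\circ\times W$, with $W^\circ\subset W$ a small affine open set. In foliated coordinates, $s$ lies in the ideal generated by the monomials in $z-p$ of weight at least $m$. Thus $s$ has order at least $m$ on the diagonal in the {\it first} variable as well. Put $\mu=m/(d+1)$ and
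$$Z_j=\{(p,z)\mid\ord_ps(\cdot,z)>j\mu\},\qquad 0\le j\le d.$$
These are decreasing proper closed sets containing the diagonal. For dimension reasons, some $Z_j$ and $Z_{j+1}$ have a common component $\sV$ containing the diagonal. Let $k$ be its codimension.

The set $Z_j$ is defined by the derivatives of $s$ of weight at most $j\mu$ in the first variable. These are families of sections of $mD$, and along $\sV$ they have order greater than $\mu$ in the first variable. Take $k$ general linear combinations of them. They cut out $\sV$ at its general point, with some multiplicity $e$.

Since $\sV$ dominates the second factor, we can compute $e$ on a transversal germ inside $W^\circ\times\{z\}$. This gives $e\ge(b\mu)^k$. If $\sF\oplus0$ is not tangent to $\sV$, we choose the germ to contain a curve in a leaf and get $e\ge a\mu(b\mu)^{k-1}$. If it is tangent, then $\sV$ contains $(p,p')$ for all $p'$ near $p$ on the leaf through $p$.

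Let $V$ be a component through $p$ of the fibre of $\sV$ over a very general $p$, containing the leaf in the tangent case. Let $mH$ be the free part of $|mD|$ on a resolution. B\'ezout's theorem gives
$$e\,\theta^{d-k}\cdot V\le m^kH^k\theta^{d-k}\le m^k\vol(2D).$$
For the last assertion take $a=b$. \qed

\begin{lemma} Let $Z$ be a projective manifold, $L$ nef, $A$ ample and $0<\alpha<1$. Suppose that $\eps(A+tL,z)\gtrsim t^\alpha$ at very general points. Let $V\ne Z$ be a very general member of a covering family of subvarieties of slope $\alpha$, with normalisation $f:V'\to Z$. Then the conormal sheaf
$$\sC=\ker(f^*\Omega^1_Z\to\Omega^1_{V'})$$
is trivial outside null divisors of $V'$, and $K_{V'}-f^*K_Z$ is linearly equivalent to a sum of null divisors.
\end{lemma}

\proof Let $V$ have dimension $d$ and codimension $k$. We may assume that the family has dimension $k$. The differential of its evaluation map gives an inclusion $\sC\subset\sO^k$. The Jacobian divisor represents $K_{V'}-f^*K_Z$. It is supported on the divisors where this inclusion degenerates or where $df$ is not injective. We must show that all of these are null.

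A function $\varphi$ vanishing to order $i$ along $V$ has a leading term in $S^i\sC$. Suppose that $df$ is not injective along a prime divisor $N$. Near a general point of $N=\{s=0\}$ write
$$f(x,s)=(x,s^l,y(x,s)),\qquad l\ge2,\quad y=O(s^l).$$
For a primitive $l$-th root of unity $\omega$ we have $y(x,\omega s)-y(x,s)=s^\beta u$ with $\beta\geq 1$ and $u|N\ne0$. Here $u|N$ is proportional to the first Puiseux coefficient of $y$ whose exponent is not divisible by $l$, so its direction varies rationally on $N$. A $j$-th derivative $\psi$ of $\varphi$ in the $y$-variables vanishes to order $i-j$ at both $y$ and $y+s^\beta u$. Therefore $\partial_u^{\,i-j}\psi=O(s^{i-j})$ on $V'$. This says that the leading term of $\varphi$ lies in $S^i\sC'$, where $\sC'\subset\sC$ consists of the forms which kill $u$ along $N$.

So if the lemma fails, there is a subsheaf $\sC'\subset\sO^k$ of rank $k$, degenerate along a non-null divisor, whose symmetric powers contain all leading terms. Put $h=t^{-\alpha}(A+tL)$. Then $h^d\cdot V$ is bounded, $\mu_{\max}(\sC')\le0$ and $\mu_{\min}(\sC')\le-t^\alpha/k$. For a fixed $c>0$ and large divisible $m$, the system $|mh|$ separates $cm$-jets at a very general point of $V$. Hence
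$$\sum_{i\le cm}h^0(S^i\sC'(mh))\gtrsim m^{d+k}.$$
Sections lie in the part of the Harder--Narasimhan filtration with non-negative slopes. In this part the last quotient of $\sC'$ occurs with exponent $\lesssim t^{-\alpha}m$. So the ranks of these parts add up to $\lesssim t^{-\alpha}m^k$. By (1.2)(2) the sum above is $\lesssim t^{-\alpha}m^{d+k}$, a contradiction for large $t$. \qed

\section{Stable nef line bundles}

The following theorem is proved in this section and the next three.

\begin{theorem} Let $X$ be a projective manifold of dimension $n$, and let $L$ be a stable nef line bundle of numerical dimension $\nu$. Suppose that
$$K_X\cdot L^\nu\cdot A^{n-\nu-1}\le0$$
for some nef and big divisor $A$. Then one of the following holds.
\begin{enumerate}
\item $n=2\nu$.
\item $X$ is birational to $G/\Gamma$. Here $G$ is a connected commutative algebraic group with $\sO(G)=\bC$, which is an extension of an abelian variety of dimension $n-\nu$ by a linear group of dimension $\nu$, and $\Gamma$ is a finite group of affine transformations of $G$.
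\end{enumerate}
\end{theorem}

From now until the end of sect.\ 5 we assume that $n\ne2\nu$. In particular $n\ge3$. We first choose a birational model.

\begin{proposition} We may replace $X$ by a birational $\bQ$-factorial projective variety, on which $L$ is still nef and Cartier, with the following properties. Let $A$ be very ample and $\gamma=L^\nu\cdot A^{n-\nu-1}$.
\begin{enumerate}
\item There are only finitely many null prime divisors. If $\Delta$ is their sum, then $(X,\Delta)$ is dlt, and all regular functions on $U=X\setminus\Delta$ are constant.
\item $P=K_X+\Delta+(2n+1)L$ lies in the closed movable cone, and $P\cdot\gamma=0$.
\item $E=\Omega^1_X(\log\Delta)$ is $\gamma$-semistable of degree $0$.
\end{enumerate}
\end{proposition}

\proof (A) On a smooth model, $K+(2n+1)L$ is pseudo-effective. Otherwise a minimal model program with scaling for this divisor ends with a Mori fibre space \cite{BCHM}. Extremal rays have length at most $2n$. So all steps are $L$-trivial, and $L$ stays nef and Cartier. The fibres would then have slope 0.

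Let $\gamma$ be formed with any nef and big $A$. By (1.2)(3), every quotient of $\Omega^1$ has non-negative $\gamma$-degree. If $K\cdot\gamma\le0$, then $\Omega^1$ is $\gamma$-semistable of degree 0, and so are its tensor powers \cite[sect.\ 2]{CP19}.

(B) Take the given $X$ and $A$. By stability a moving divisor has positive $\gamma$-degree. So a rational function whose polar divisor has degree 0 is constant.

Consider the rational 1-forms whose polar divisors have degree 0. Let $\eta_1,\dots,\eta_k$ be a maximal set of such forms independent over $\bC(X)$, and let $\eta=\sum f_i\eta_i$ be another one. Each $f_i$ is a ratio of two wedge products of these forms. By semistability of $\Omega^k$, the zero divisor of a non-zero such product has degree 0. Hence the $f_i$ are constant, and our forms span a space of dimension at most $n$. Every homological relation among null divisors is the residue of a logarithmic 1-form. So there are at most $n+b_2(X)$ null divisors. This is the argument of \cite{Jo78}.

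(C) Blow up inside the null divisors until their union $\Delta$ has simple normal crossings. The new divisors are again null. Put $D=K+\Delta+(2n+1)L$. Run a $D$-minimal model program with scaling of an ample $A_0$, and stop when $D+\eps A_0$ is nef \cite{BCHM}. As in (A), all steps are $L$-trivial. For small $\eps$ the contracted divisors are exactly the components of the negative part of the divisorial Zariski decomposition of $D$ \cite{Na04}. So the image $P$ of $D$ is in the closed movable cone, and (1) holds.

Let $P'$ be the positive part of $D$ on a common resolution. It pushes forward to $P$, and it is pseudo-effective on every prime divisor. Hence its intersection with $n-1$ nef classes is monotone in each of them. Since the old divisor $A$ is big,
$$0\le P\cdot\gamma_{\rm new}\lesssim P'\cdot\gamma_{\rm old}\le D\cdot\gamma_{\rm old}\le0.$$
This proves (2). In particular $K_X\cdot\gamma=0$ on the new model. Now (3) follows from (A), applied on a resolution. \qed

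\section{The second Chern class}

\begin{setup} {\rm Let $X$ be as in (2.2). Put $\alpha=\nu/n$ and
$$h=t^{-\alpha}(A+tL).$$
Constants do not depend on $t$, and $o(1)$ refers to $t\to\infty$. The integer $m$ is chosen after $t$ and is large and divisible. Slopes of sheaves are taken with respect to $h$ unless $\gamma$ is mentioned. We have $1\le h^n\lesssim1$, and stability gives
$$h^{\dim V}\cdot V\ge t^{1/n}\quad\text{for moving $V$ with $0<\dim V<n$.}\eqno(3.1.1)$$
If $N$ is a Weil divisor with $N\cdot\gamma\ge0$ and $N+cA\geq 0$, then expanding $(N+cA)\cdot h^{n-1}$ gives
$$N\cdot h^{n-1}\ge t^\alpha\,N\cdot\gamma-O(c\,t^{\alpha-1}).\eqno(3.1.2)$$
A fixed divisor of $\gamma$-degree 0 has $h$-degree $O(t^{\alpha-1})$. Apply (3.1.2) to the negatives of the determinants of subsheaves of $E$ and $E^*$. It follows that all Harder--Narasimhan slopes of $E$ are $O(t^{\alpha-1})$.

We say that a subspace or subsheaf has {\it proportion} $p$ if its rank is $p$ times the full rank.}
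\end{setup}

The following remark is used twice. Let $\sO^\rho\subset\sG$ with $\sG$ reflexive, and let $e_i(N)$ be the exponents of the elementary divisors of this inclusion along a prime divisor $N$. The divisor $\sum_{N,i}e_i(N)N$ has degree at most $\rho\mu_{\max}(\sG)$. Given $\eps>0$, put $b_N=\lfloor\sum_ie_i(N)/\eps\rho\rfloor$. Then
$$\sum_N b_N\,N\cdot h^{n-1}\le\mu_{\max}(\sG)/\eps,\qquad\#\{i\mid e_i(N)>b_N\}\le\eps\rho.\eqno(3.1.3)$$

\begin{lemma} Given $\eps>0$ there is a constant $c$ with the following property. For all large $t$ there are $l>0$ and a line bundle $M$, with $clh-M$ nef, such that the sections of $S^lE\otimes M$ span a subspace of proportion at least $1-2\eps$ in every fibre over a big open subset of $U$.
\end{lemma}

\proof (1) We first treat the general point. By (1.2)(1), $|mh|$ separates jets of order $l_0=m/2n$ at a general point. Choose $\rho=\binom{l_0+n}n$ sections which form a basis of these jets. For an integer $b$ they give an injection
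$$H^0(bmh)^{\oplus\rho}\to H^0(X_{\rm reg},J^{l_0}(mh)\otimes\sO(bmh)).$$
Filtering the jet bundle and using $\Omega^1_X\subset E$, we obtain
$$\sum_{l\le l_0}h^0\big(S^lE((b+1)mh)\big)\ge\rho\,h^0(bmh).$$
For large $t$ the sheaves on the left have $\mu_{\max}\le(b+2)mh^n$. The terms with $l\ge l_0/2$ account for at least half of the total rank $\rho$. Suppose that in each of them the sections generate a subsheaf of proportion less than $1-\eps$. Then (1.2)(2) gives $(1-\eps/2)(b+2)^n\ge b^n$ as $m\to\infty$. This is false for large $b=b(\eps)$.

So we find $l$ and $k\lesssim l$ such that the sections of $\sG=S^lE(kh)$ generate a subsheaf of proportion at least $1-\eps$.

(2) Apply (3.1.3) to a maximal independent set of sections. A prime divisor $N\not\subset\Delta$ has degree at least $t^\alpha$. Hence there is an integer $j\lesssim lt^{-\alpha}$ with $b_N\le j$ for all such $N$.

The Atiyah algebra of the triple $(E,A,L)$ is a fixed reflexive sheaf, so it is spanned after twisting by some $c_1A$. Its twisted sections act as first order differential operators $\sG(iA)\to\sG((i+c_1)A)$, and their symbols span the tangent space in codimension 1. Apply at most $j$ of them to the sections of $\sG$, and multiply by sections of multiples of $A$. We get sections of $\sG(jc_1A)$.

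By the Leibniz rule, the sheaf they generate contains locally the derivatives of order at most $j$ of all $\sO$-linear combinations of the original sections. Differentiating transversally to $N$ removes every elementary divisor of exponent at most $j$. So the proportion along $N$ is at least $1-2\eps$. Put $M=kh+jc_1A$ and note that $h-t^{-\alpha}A$ is nef. \qed

In codimension 2, the pair $(X,\Delta)$ is locally the quotient of a normal crossing pair by a finite group acting freely in codimension 1. Fix a finite normal cover $\tilde X\to X$ which factors locally through these charts \cite[sect.\ 2]{Mu83}. On $\tilde X$ the sheaf $E$ is locally free in codimension 2.

For given $t$, let $\Sigma\subset\tilde X$ be the intersection of very general members of $|k_1h|,\dots,|k_{n-2}h|$, where $0\ll k_1\ll\dots\ll k_{n-2}$. This is a normal surface on which $E$ is locally free and $P$ is nef. By the restriction theorem \cite[5.4]{La04a}, cutting with $\Sigma$ preserves the Harder--Narasimhan filtrations of $E$ on $\tilde X$ and on the normalised components of the preimage of $\Delta$. We divide intersection numbers on $\Sigma$ by $\prod k_i$.

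\begin{proposition} There is a constant $c$ such that $E\langle c(h+P)\rangle$ and $E^*\langle c(h+P)\rangle$ are nef on $\Sigma$ for all large $t$.
\end{proposition}

\proof Since $E^*=\bigwedge^{n-1}E\otimes\det E^*$ and $P-\det E$ is nef, it suffices to treat $E$. Let $C$ be the normalisation of a curve in $\Sigma$.

(1) Suppose that $C$ does not lie over $\Delta$. Let $\mu_1\ge\dots\ge\mu_n$ be the slopes of $E|C$. Those of $S^lE|C$ are the sums $\sum a_i\mu_i$ with $\sum a_i=l$. The exponents with $a_n\ge(1-\frac1{2n})l$ have proportion at least $(2n)^{1-n}$. Apply (3.2) with $2\eps<(2n)^{1-n}$. Then one of these exponents satisfies $\sum a_i\mu_i\ge-clh\cdot C$. Therefore
$$-ch\cdot C\le\mu_n+\frac{\mu_1-\mu_n}{2n}\le\frac{\mu_n}2+\frac{\det E\cdot C}{2n}.$$
So $\mu_n\ge-(2ch+P)\cdot C$.

(2) Suppose that $C$ lies over a component $N$ of $\Delta$. In the local charts, the residue sequence exhibits $E|C$ as an extension of $\sO_C$ by the orbifold cotangent bundle of $(N,{\rm Diff})$, where $K_N+{\rm Diff}=(K_X+\Delta)|N$. The class $P|N$ is pseudo-effective, and $h-(2n+1)L$ is nef for large $t$. So $K_N+{\rm Diff}+h$ is pseudo-effective. By (1.2)(3) and the choice of $\Sigma$, the bundle $E\langle h\rangle|C$ is nef. \qed

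\begin{corollary} On $\tilde X$ we have $c_2(E)\cdot h^{n-2}\to0$ as $t\to\infty$.
\end{corollary}

\proof The classes $P$ and $L$ are nef on $\Sigma$ and have $h$-degree $o(1)$. By the Hodge index theorem, $P^2$, $P\cdot L$ and $L^2$ are $o(1)$ on $\Sigma$. A nef bundle satisfies $0\le c_2\le c_1^2$. So (3.3) shows that $c_2(E)\cdot h^{n-2}$ is bounded. But
$$c_2(E)\cdot h^{n-2}=t^{2\alpha-\nu}\,c_2(E)\cdot(A+tL)^{n-2},$$
and $2\alpha$ is not an integer. Hence only negative powers of $t$ occur. \qed

\begin{theorem} Let $\delta>0$. For large $t$ and large divisible $m$ there is an effective Weil divisor $N_m$ on $X$ with $N_m\cdot h^{n-1}\le\delta m$ and the following property. For $j\le m$, the sections of $\sG=(E\oplus E^*)^{\otimes j}(\delta mh)$ generate a subsheaf which contains $\sG(-N_m)$ in codimension 1.
\end{theorem}

\proof Put $F=\sO\oplus(E\oplus E^*)^{\oplus2n}$. All Schur powers of $E\oplus E^*$ of degree at most $m$ are direct summands of $S^mF$. So it suffices to treat $S^mF$, and we may lose constant factors in $\delta$. Let $r$ be the rank of $F$, and fix $\eps>0$ with $(1-2\eps)2^{1-r}>2\eps$.

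(1) We count sections of $\sG=S^mF(-cmP)$ on $\tilde X$, with $c$ as in (3.3). Let $\rho$ be its rank and write $\varphi=h^0-h^1$. We begin on $\Sigma$.

If $x\le-c-1$, then $\varphi(\Sigma,\sG(xmh))=0$ by (3.3), Serre duality and Fujita vanishing. Let $-c-1\le x\le\delta$, and measure dimensions in units of $\rho m^2h^n\prod k_i/2$. Riemann--Roch, (3.4) and its proof give $\chi=x^2+o(1)$. Duality and (1.2)(2) give $h^2\le\min(x,0)^2+o(1)$. Hence
$$\varphi(\Sigma,\sG(xmh))\ge\max(x,0)^2-o(1),$$
uniformly in $x$.

Let $Y'\in|kh|$ be one step $Y'\subset Y$ in the chain of complete intersections from $\Sigma$ to $\tilde X$. The restriction sequence gives
$$\varphi(Y,\sG(ih))-\varphi(Y,\sG((i-k)h))\ge\varphi(Y',\sG(ih)).$$
Moreover $\varphi(Y,\sG(ih))=0$ for $i\ll0$, because $\sG|Y$ is reflexive. Summing these inequalities $n-2$ times, we find for large $m$
$$\frac{h^0(\tilde X,\sG(\delta mh))}{\rho\, m^nh^n}\ge\int_0^\delta\frac{(\delta-x)^{n-3}}{(n-3)!}\,\frac{x^2}2\,dx-o(1)=\frac{\delta^n}{n!}-o(1).$$
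By (1.2)(2), these sections generate a subsheaf of proportion $1-o(1)$.

(2) Multiply by a section of the big divisor $m(\delta h+cP)$. Then push forward to $X$, using a fixed embedding of the direct image of $\sO_{\tilde X}$ in a sum of line bundles. We conclude that on $X$ the sections of $S^mF(3\delta mh)$ generate a subsheaf of proportion at least $1-\eps$.

(3) Let $W$ be a vector space of dimension $r$, and let $R\subset S^{2m}W$ and $R'\subset S^mW^*$ have proportion at least $1-2\eps$. Then the contraction $R\otimes R'\to S^mW$ is onto. Indeed, if $0\ne u\in S^mW^*$ kills the image, then $uR'$ annihilates $R$. But $uR'$ has proportion at least $(1-2\eps)2^{1-r}>2\eps$ in $S^{2m}W^*$.

Now $F\simeq F^*$. Apply (3.1.3) to the sections from (2) in degrees $2m$ and $m$, and let $N_m$ be the sum of the two divisors $\sum b_NN$. Its degree is $\lesssim\delta m$. By the contraction statement and Nakayama's lemma, the sections of $S^mF(9\delta mh)$ generate a sheaf containing $S^mF(9\delta mh-N_m)$ in codimension 1. \qed

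\section{The holonomy group}

\begin{setup} {\rm From now on we allow ourselves to replace $X$ by a finite normal cover which is \'etale in codimension 1 over $U$, and we pull back $E$, $A$, $L$ and $\Delta$. Then $U$ is still klt, $\sO(U)=\bC$ and $E|U=\Omega^1_U$. The null divisors are still the components of $\Delta$, and (3.1) and (3.5) remain valid.

A $\GL_n$-module $M$ defines a reflexive sheaf $M(E)$, which is $\gamma$-semistable of degree 0. A {\it null line} is a saturated rank 1 subsheaf of some $M(E)$ of $\gamma$-degree 0. Since $\Delta\cdot\gamma=0$, degrees with respect to $\gamma$ make sense for bundles on big open subsets of $U$. In this section $\bP(M)$ is the space of lines in $M$.}
\end{setup}

\begin{lemma} After such a cover, the frame bundle of $E$ has a reduction $\sP$ to a connected group $H\subset\GL_n$ over a big open subset $U^\circ\subset U$, such that
\begin{enumerate}
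\item every null line is associated with an $H$-invariant line;
\item all vector bundles associated with $\sP$ are $\gamma$-semistable of degree $0$.
\end{enumerate}
\end{lemma}

\proof A null line $\ell\subset M(E)$ gives an equivariant map from the frame bundle, over a big open set, to $\bP(M)$. Consider an invariant closed subset which does not contain the image, and let $I$ be its ideal. For large $k$ the map $I_k(E)\to\ell^{-k}$ is non-zero. By semistability it is onto in codimension 1 on $U$. So no divisor of $U$ is mapped into our subset.

It follows that the closure of the image has no non-constant invariant rational function. Thus it has a dense orbit, and over a big open subset of $U$ the image is this orbit. This gives a reduction $\sP$ to the stabiliser $H$. Choose $\ell$ with $H$ minimal. Considering $\ell\otimes\ell'$ for another null line $\ell'$ proves (1).

A character $\chi$ of $H$ defines line bundles $\sL_\chi$ on $\GL_n/H$ and on $U^\circ$. On the orbit, $\sL_\chi(k)$ has a section for large $k$. So $\sL_\chi\otimes\ell^{-k}$ is a quotient of some $M'(E)$, and $\sL_\chi\cdot\gamma\ge0$. The same holds for $\chi^{-1}$, so the degree is 0. Every $H$-module is a subquotient of a $\GL_n$-module, and (2) follows.

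If $H$ is not connected, pass to a component of the \'etale cover $\sP/H^0$. The same argument shows that characters of $H^0$ have degree 0 there. By Chevalley's theorem $H^0$ is then the stabiliser of a null line. So the group decreases, and after finitely many steps it is connected. \qed

Let $M$ be a $\GL_n$-module and $0<\delta\le1$. By (3.5), for large $t$ the sections of $S^mM(E)^*(\delta mh)$ generate this sheaf in codimension 1, up to a divisor $N_m$ of degree at most $m$. Take any space of sections with this property, and let $m\xi'$ be the free part of the corresponding linear system on a model of $\bP(M(E))$. We call $\xi'$ a {\it free tautological class}. It is nef, and it is $\sO(1)$ on a general fibre.

\begin{lemma} Fix $M$, $\delta$ and a constant $b$. For large $t$ the following holds.
\begin{enumerate}
\item Let $V\subset\bP(M(E))$ be a subvariety meeting a very general fibre, with $(h+\xi')^{\dim V}\cdot V\le b$. Then either $V$ lies in a fibre, or $V$ is the bundle associated with an $H$-invariant subvariety of $\bP(M)$.
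\item Let $V\subset X\times X$ be moving, of degree at most $b$ with respect to $h_1+h_2$. Then $V$ is a point, a fibre of a projection, $X\times X$, or a correspondence which is generically finite over both factors and satisfies $\nu((L_1+L_2)|V)=\nu$.
\end{enumerate}
Here indices denote pull-backs from the factors.
\end{lemma}

\proof (1) The image of $V$ in $X$ has $h$-degree at most $b$. By (3.1.1) it is a point or $X$. In the second case let the general fibre of $V$ have dimension $k$ and degree $v$; then $v\le b$. The Chow forms of the fibres define a saturated rank 1 subsheaf $\ell\subset(S^vM(E))^{\otimes(k+1)}$. Over a general complete intersection curve we have $-\deg\ell=\sO(1)^{k+1}\cdot V$.

Over this curve, $\xi'-(\sO(1)+\delta h-N_m/m)$ is an effective vertical divisor, and both classes are relatively nef. Hence
$$-\ell\cdot h^{n-1}\le\xi'^{\,k+1}\cdot h^{n-1}\cdot V+(k+1)v.$$
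The right side is bounded, and only finitely many modules occur. By (3.1.2) the non-negative integer $-\ell\cdot\gamma$ vanishes for large $t$. Now apply (4.2)(1).

(2) The image of $V$ under either projection and the general fibres have degree at most $b$. By (3.1.1) they have dimension 0 or $n$. For a correspondence we have $t^{\nu(V)-\nu}\le b$, so $\nu(V)=\nu$. \qed

\begin{lemma} If there is a moving correspondence as in (4.3)(2), then $H$ is trivial.
\end{lemma}

\proof Apply (1.5) on the square of a resolution of $X$. The hypothesis on Seshadri constants holds by (1.2)(1). The conormal sheaf of $V$ maps generically isomorphically to $p_2^*\Omega^1$. So on the normalisation of $X$ in $\bC(V)$, the pull-back of $E$ has a rational frame $\sigma$ which is regular over $U$.

The product of the conjugates of $(\sigma,1)$ is a section of some $S^k(E^{\oplus n}\oplus\sO)$ over $U$. It spans a subsheaf of non-negative $\gamma$-degree, hence a null line. The connected group $H$ preserves this line, and therefore the line spanned by each factor. So $H$ fixes a frame. \qed

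\begin{theorem} The group $H$ is trivial. Hence $U$ is smooth and $T_U$ is trivial.
\end{theorem}

\proof The second statement follows from the first, since a klt variety with locally free tangent sheaf is smooth \cite[6.1]{GKKP}. Suppose that $H\ne1$. By (4.4) there are no correspondences as in (4.3)(2).

\vskip.2cm\noindent
(1) {\it The bundles.} Let $B\subset H$ be a Borel subgroup. It has a quotient $S=B/B'$ isomorphic to $\bG_m$ or $\bG_a$. Put
$$Y=\sP/B,\qquad Z=(\sP/B'\times\sP/B')/S.$$
Let $e=\dim H/B$ and $d=\dim Y=n+e$. Then $Z\to Y\times Y$ is an $S$-torsor. It has a canonical section over the diagonal, which we denote by $Y\subset Z$.

Fix a smooth projective model $\bar Y\supset Y$ over $X$ whose boundary $\partial$ is a divisor. Let $\Lambda$ be the lattice generated by the components of $\partial$ and by extensions of the line bundles $\sL_\chi$, where $\chi$ is a character of $B$. Fix a norm on $\Lambda$.

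Extend $Z$ to a torsor $Z^\circ$ over $\bar Y\times\bar Y$, under $\bG_m$ if $S=\bG_m$, and under a line bundle $\sO(k\partial_1+k\partial_2)$ if $S=\bG_a$. In both cases $S$ acts on $Z^\circ$. Complete it to a $\bP_1$-bundle $\bar Z=Z^\circ\cup Z_\infty$.

For a large integer $\lambda$ put
$$q=\lambda^d,\qquad w=\lambda^e,\qquad Q=\lambda w,\qquad w_Z=\lambda^{1/(2d+1)}w.$$
Then $w\le w_Z\le Q\le q$, $w^d=q^e$ and $w_Z^{2d+1}=w^{2d}Q$. In this proof constants are independent of $\lambda$. We take $\delta=1/2q$ and choose $t$ large after $\lambda$.

\vskip.2cm\noindent
(2) {\it The divisors.} Realise $B$ as the stabiliser of a line in a $\GL_n$-module $M$. Then $Y\subset\bP(M(E))$; let $\xi'$ be a free tautological class. The sections defining $m\xi'$ have poles of order $O(m)$ along $\partial$. So for a fixed $\xi=\sO(1)+c\partial$ we have $\xi+\delta h\ge\xi'+\partial$.

For every $\chi$, some $\sO(k)\otimes\sL_\chi^{-1}$ has a section on $\GL_n/B$, and so it is a quotient of some $M'(E)$ on $Y$. Apply (3.5) for a set of generators $\pm\chi$. With $D=h+q\xi$ we obtain
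$$h+q\xi'\le2D,\qquad q\Theta\le c|\Theta|D\quad\text{for }\Theta\in\Lambda.\eqno(4.5.1)$$

The direct image of $\sO(j\xi)$ on $X$ has rank $\lesssim j^e$. By (4.2)(2) it is $\gamma$-semistable of degree 0. Expanding along a fixed multisection filters it by subsheaves of sums of copies of $\sO(cjA)$. So by (3.1.2) its maximal slope is $O(jt^{\alpha-1})$. Now (1.2)(2) gives $\vol(D)\lesssim q^e=w^d$.

Similarly $Z=(\sP\times\sP)/B''$ for a closed subgroup $B''\subset B\times B$. So $Z$ embeds in a bundle $\bP(M'(E)\boxtimes M'(E))$. Exterior products of the sections in (3.5) define a nef class $\zeta'$, which is a free tautological class over the general slices $\{x\}\times X$ and $X\times\{x\}$. Characters of $B''$ extend to $B\times B$, so $\sO(1)|Z$ is the pull-back of some $\sL_\chi\boxtimes\sL_{\chi'}$. Put
$$D_Z=D_1+D_2+QZ_\infty,\qquad\theta=h_1+h_2+q(\xi'_1+\xi'_2)+Q\zeta'.$$
By (4.5.1) we have $\theta\le cD_Z$. The direct image of $\sO(mQZ_\infty)$ on $\bar Y\times\bar Y$ is filtered by $O(mQ)$ line bundles $\Theta\boxtimes\Theta'$ with $|\Theta|,|\Theta'|\lesssim mQ$. These two facts give
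$$w_Z^{2d+1}\lesssim\vol(D_Z)\lesssim w_Z^{2d+1}.$$

\vskip.2cm\noindent
(3) {\it The widths.} We claim that
$$\wid(D)\lesssim w,\qquad\wid(D_Z)\lesssim w_Z.$$
We may assume that the widths exceed 1, and we apply (1.4) with $b\geq 1$ close to the width. The resulting subvariety $V$ has degree bounded independently of $t$, so (4.3) applies. It suffices to show that this degree is at least $w^{\dim V}$ in the first case and at least $w_Z^{\dim V}$ in the second.

Since $H$ is transitive on the fibres of $Y$, in the first case $V$ lies in a fibre. Its degree with respect to $h+q\xi'$ is at least $q^{\dim V}$.

In the second case consider the image of $V$ in $X\times X$.
\begin{itemize}
\item If it is a point, then $\theta^{\dim V}\cdot V\ge Q^{\dim V}$.
\item If it is $\{x\}\times X$, then by (4.3)(1) the fibres of $V$ are invariant under $1\times H$. So $V$ is the preimage of $V_1\times Y$, with $V_1$ in a fibre of $Y$. Its degree is at least $q^{\dim V_1}w^dQ\ge w_Z^{\dim V}$. The case $X\times\{x\}$ is symmetric.
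\item If it is $X\times X$, apply (4.3)(1) to the slices in both directions. The fibres of $V$ are then invariant under $H\times H$, so $V=Z$. This is excluded.
\end{itemize}
This proves the claim.

We need the first bound also for tensors. Let $\sT$ be a fixed vector bundle on $\bar Y$ whose restriction to $Y$ has a filtration with quotients of the form $E$ or $\sL_\chi$. An example is $\Omega^1_{\bar Y}$. Let $a$ be large and divisible.
\begin{quote}
$(*)$ If $j\lesssim aq$ and $|\Theta|\lesssim aq$, then a non-zero section of $\sT^{\otimes j}(\Theta+aD)$ vanishes at a very general point to order $\lesssim aw$.
\end{quote}
Indeed, pass to the leading graded piece of the section. Contract it with a suitable section of a tensor power of $E^*$, twisted by $O(a)h$; such a section exists by (3.5). The result is a non-zero section of a line bundle, with additional poles of order $O(j)$ along $\partial$. The vanishing order has not decreased. By (4.5.1) its class is at most $caD$.

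\vskip.2cm\noindent
(4) {\it Vanishing along $Y$.} Let $W=H^0(\bar Z,mD_Z)$ and $R=\dim W$, so that $R\gtrsim(w_Zm)^{2d+1}$. Put $J=c_1\lambda^{1/(d+1)}w$ with a small constant $c_1>0$; note that $J\le Q$.

The conormal bundle $\sT$ of $Y\subset Z$ has rank $d+1$ and is of the type just considered. For $j\le Jm$, the leading terms of order $j$ along $Y$ of elements of $W$ are sections of $S^j\sT(2mD)$ with poles of order $O(mQ)$ along $\partial$. By $(*)$ they form a space of dimension $\lesssim(Jm)^d(wm)^d$. So vanishing to order $Jm$ along $Y$ imposes
$$\lesssim(Jm)^{d+1}(wm)^d=c_1^{d+1}(w_Zm)^{2d+1}$$
conditions. For small $c_1$, at least half of a suitable basis of $W$ vanishes to this order along $Y$.

\vskip.2cm\noindent
(5) {\it The Wronskian.} By (3), the jet map $W\otimes\sO\to J^k(mD_Z)$ is generically injective for some $k\lesssim w_Zm$. Filter the jets by order. The leading graded piece of the $R$-th exterior power of this map is a non-zero section
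$$\Phi\in H^0\big(Z^\circ,(\Omega^1)^{\otimes j}(RmD_Z)\big),\qquad j\le Rk.$$
Its local coefficients are $R\times R$ minors of the matrix of derivatives of order at most $k$ of a basis of $W$. For large $\lambda$ we have $k\le Jm/2$. So by (4), $\Phi$ vanishes along $Y$ to order at least $RJm/4$.

The space $W$ is $S$-invariant, so $\Phi$ is an eigenvector for $S$. If $S=\bG_m$, its weight is $O(RmQ)$. Filter $\Omega^1_{Z^\circ}$ by pull-backs from $\bar Y\times\bar Y$ and pass again to the leading piece. This piece descends to $\bar Y\times\bar Y$, after a twist by $\sL_\chi\boxtimes\sL_\chi^{-1}$ with $|\chi|\lesssim RmQ$. It vanishes along the diagonal to order at least $RJm/4$.

Restrict it to $\{y\}\times\bar Y$ for a very general $y$, and apply $(*)$ with $a=Rm$. We get $J\lesssim w$, which is false for large $\lambda$. \qed

\section{Construction of the group}

By (4.5), the Lie algebra $\fg=H^0(U,T_U)$ has dimension $n$ and trivialises $T_U$. Its elements may have poles along $\Delta$, so it is not yet clear that they integrate algebraically. We write $xe^v$ for the local or formal flow of $v\in\fg$ at time 1. Flows compose by the Campbell--Hausdorff formula. Let $\sD$ be the foliation on $U\times U$ spanned by the fields $(v,v)$.

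\begin{proposition} The Zariski closure $V\subset X\times X$ of a very general leaf of $\sD$ has dimension $n$, and $\nu((L_1+L_2)|V)=\nu$.
\end{proposition}

\proof Let $I\subset\GL(\fg)$ be the Zariski closure of the group generated by the $e^{\ad v}$. For $(x,y,g)\in U\times U\times I$ we use the formal coordinates
$$\beta(w,z)=(xe^w,\ ye^ze^{gw}),\qquad w,z\in\fg,$$
at $(x,y)$. Give weight $1/J$ to $w$ and $1/\eps$ to $z$. Let $W=H^0(X\times X,m(h_1+h_2))$ and $R=\dim W$, so that $R\gtrsim m^{2n}$. We will choose, in this order, a small $\eps$ with $1/\eps$ integral, large integers $J$ and $a$, then $t$, then $m$.

\vskip.2cm\noindent
{\bf Claim.} For all $(x,y,g)$ there is $0\ne s\in W$ such that $s\circ\beta$ has weighted order at least $m$.
\vskip.2cm

The claim implies the proposition. For $g=1$ the sets $z={\rm const}$ are the leaves of $\sD$. Apply (1.4) with $D=\theta=h_1+h_2$ and weights $1/J$, $1/\eps$. All moving subvarieties have degree at least 1, so for large $J$ the second inequality of (1.4) is impossible. We get a proper subvariety of bounded degree which contains a very general leaf. It dominates both factors, and (4.3)(2) applies.

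\vskip.2cm\noindent
(1) Suppose that the claim is false, and fix a very general $x$. Then for general $(y,g)$ the coefficients of weight less than $m$ of $s\circ\beta$ determine $s$. Order the monomials compatibly with multiplication. Let $\Phi(y,g)$ be the lexicographically first non-zero $R\times R$ minor of the coefficient matrix.

A change of local trivialisation acts triangularly on this matrix. So $\Phi$ is a section of $Rmh$ on $U$, with poles of order $O(RJm)$ along $\Delta$. It is polynomial in $g$ of degree at most $RJm$. Let $\bar I$ be the closure of $I$ in $\bP({\rm End}\,\fg\oplus\bC)$. Then $\Phi$ is a section of $RmD$ on $X\times\bar I$, where
$$D=(h+cJ\Delta)\boxtimes\sO(J).$$
By (1.2)(2), for large $t$ the volume of $D$ is bounded in terms of $J$.

\vskip.2cm\noindent
(2) Fix $u_0\in\fg$ and put $\Lambda=\bC[\tau]/(\tau^{am})$. Consider the $\Lambda$-linear map on $W\otimes\Lambda$ given by
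$$s\mapsto s(x',\,x'e^{\tau u_0}e^{z'})\mod(z')^{2\eps m},$$
where $x'$ ranges over $U$. The number of generators of its image equals the dimension of the socle of the image.

An element of the socle has the form $\tau^{am-1}f(x',z')$. The leading term of $f$ in $z'$ is a section of $S^i\fg^*\otimes\sO(2mh)$ over $U$, with $i<2\eps m$. It is obtained from regular sections by applying $O(am)$ vector fields from $\fg$. So it has poles of order $O(am)$ along $\Delta$. Since $\Delta\cdot h^{n-1}=o(1)$, (1.2)(2) shows that for large $t$ the socle has dimension $\lesssim\eps^nm^{2n}$, with a constant independent of $a$.

We choose $\eps$ so that this is at most $R/2$. Then the kernel of our map contains a free direct summand of $W\otimes\Lambda$ of rank at least $R/2$.

\vskip.2cm\noindent
(3) Let $\sF$ be the foliation on $U\times I$ with leaves $u\mapsto(ye^u,e^{-\ad u}g)$. At $(x,1)$ we have foliated coordinates
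$$(u,\vartheta)\mapsto(xe^u,\ e^{-\ad u}e^\vartheta),\qquad u\in\fg,\quad\vartheta\in{\rm Lie}\,I.$$
For these values of $(y,g)$, the second component of $\beta(w,z)$ is
$$x\,(e^ue^ze^{-u})\exp(e^\vartheta w)\,e^u=x'e^ue^{z'},\qquad x'=xe^w,$$
where $z'$ lies in the ideal $(z,\vartheta)$.

Restrict to an arc $u=\tau u_0$, $\vartheta=\tau^{a/\eps}\vartheta_0$. By (2), at least half of a suitable basis of $W[[\tau]]$ satisfies
$$s\circ\beta\in(\tau^{am})+(z,\vartheta)^{2\eps m}.$$
The monomials of weight less than $m$ have degree less than $\eps m$ in $z$. So their coefficients in these $s\circ\beta$ are divisible by $\tau^{am}$. Thus $\Phi$ vanishes on every such arc to order at least $Ram/2$.

This means that $\Phi$ has order at least $Rm/2$ at $(x,1)$, if $u$ has weight $1/a$ and $\vartheta$ has weight $1/\eps$. Right translations of $I$ preserve $D$ and $\sF$. So such a section exists at every very general point of $X\times\bar I$.

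\vskip.2cm\noindent
(4) Apply (1.4) on a resolution, with $\theta=h\boxtimes\sO(1)$. For large $a$ we get a proper subvariety of $X\times\bar I$ of bounded degree which contains a leaf of $\sF$. It dominates $X$. By (4.3)(1) for a trivial module it has the form $X\times V'$. But the projection of a leaf is Zariski dense in $I$, so $V'=\bar I$. This contradiction proves the claim. \qed

\noindent{\bf Proof of Theorem 2.1.}
(1) Let $V$ be as in (5.1). The set $V\cap(U\times U)$ is $\sD$-invariant of dimension $n$. So it is smooth and \'etale over both factors. By (1.3)(2), $L_1$ and $L_2$ have the same null divisors on a resolution of $V$. Hence a divisor which dominates a divisor of $U$ under one projection is not mapped into $\Delta$ by the other. By purity, the normalisations of $U$ in $\bC(V)$ through $p_1$ and $p_2$ are both \'etale over $U$.

The same is true for the Galois closure of $\bC(V)$, through $p_1$, over the function field of the original variety. We obtain \'etale covers $U_1,U_2$ of $U$, with $U_1$ Galois over the original variety, and a birational map $U_1\dashrightarrow U_2$ which preserves every $v\in\fg$.

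There are only countably many pairs of covers and countably many components of their Chow varieties. So for one pair the graphs of these maps form a covering family. Compose with the inverse of one of them and replace $U$ by $U_1$. Then the leaf of $\sD$ through a general point $(x,y)$ is the graph of a birational map $\varphi_{x,y}$, which depends rationally on $(x,y)$. It is the unique map preserving all $v\in\fg$ and sending $x$ to $y$.

\vskip.2cm\noindent
(2) Fix a general point $o$ and put $y\cdot z=\varphi_{o,y}(z)$. By uniqueness, $\varphi_{o,y}\varphi_{o,z}=\varphi_{o,y\cdot z}$ and $y=\varphi_{z,y\cdot z}(o)$. So this is a birational group law. By Weil's theorem \cite{We55}, $U$ is birational to a connected algebraic group $G$, and $\fg$ becomes the space of left invariant vector fields.

Consider the rational map from $U$ to a compactification of $G$ which is equivariant for right translations. Its indeterminacy locus and the preimage of the boundary are $\fg$-invariant, hence empty. The map is \'etale, so $U\subset G$ is open. Thus $\sO(G)=\bC$, and $G$ is commutative \cite{Br09}. The Galois group $\Gamma$ of $U$ over the original variety preserves $\fg$. So it acts on $G$ by affine transformations.

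\vskip.2cm\noindent
(3) Let $G$ be an extension of the abelian variety $T$ by a linear group of dimension $r<n$. It remains to show that $r=\nu$. Write $G$ as a fibre product over $T$ of $r$ torsors under $\bG_m$ or $\bG_a$. Let $\bar G$ be the fibre product of the corresponding flat $\bP_1$-bundles. Their tautological classes $\xi_i$ are nef with $\xi_i^2=0$, and each boundary component is numerically some $\xi_i$. Put $L_0=\sum\xi_i$, so that $\nu(L_0)=r$.

Take a common resolution of $X$ and $\bar G$ which is an isomorphism over $U$, and let $\mu$ be its map to $\bar G$. All divisors outside $U$ lie over $\Delta$ and are null. Hence $L_0\cdot\gamma=0$, and $L_0\le cL$ by (1.3)(1).

Write $\mu_*L\equiv\eta+\sum a_i\xi_i$ with $\eta$ coming from $T$. Since $L-\eta$ is represented by a divisor supported outside $U$, we have $\eta\cdot\gamma=0$. Intersecting the pseudo-effective class $\mu_*L$ with $L_0^r$ and the preimages of curves in $T$ shows that $\eta$ is nef. A non-zero nef class on $T$ has a multiple represented by a moving divisor. So $\eta\equiv0$.

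Consequently $L\cdot L_0^r\cdot(L_0+\omega)^{n-r-1}=0$ for $\omega$ ample on $T$, and (1.3)(1) applies again. Altogether
$$c^{-1}L_0\le L\le cL_0,\qquad\mu_*L\equiv\sum a_i\xi_i.\eqno(5.1.1)$$
In particular $r=\nu$. \qed

\section{Anticanonical bundles}

\begin{theorem} Let $X$ be a projective manifold of dimension $n$ with $-K_X$ nef and stable, of numerical dimension $\nu$. Then either $n=2\nu$, or $X$ contains a commutative algebraic group as a dense open subset and $q(X)=n-\nu$. In particular, if $X$ is rationally connected, then $n=2\nu$.
\end{theorem}

\proof Suppose that $n\ne2\nu$. Theorem 2.1 applies to $L=-K_X$, and we keep the notation $G,\Gamma,T,\bar G,L_0$ from its proof.

\vskip.2cm\noindent
(1) We show that $G/\Gamma$ is terminal, and that it is singular unless $\Gamma$ consists of translations.

Let $G_1\subset G$ be a connected subgroup whose linear part has dimension $r_1$. The intersection of a $G_1$-invariant subvariety of $\bar G$ with $\xi_i$ is represented by an effective invariant cycle. Invariant subvarieties have dimension at least $\dim G_1-r_1$. So $L_0$ has numerical dimension at most $r_1$ on the closure of a coset of $G_1$. By (5.1.1) the same holds for $L$ and a very general coset. By stability, $G$ is not isogenous to a product of two positive dimensional subgroups.

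Let $\varphi\ne1$ be the linear part of an element of $\Gamma$. Since $G$ is isogenous to $\ker(\varphi-1)^0\times{\rm im}(\varphi-1)$, the map $\varphi-1$ is an isogeny. So the element has fixed points, and they are isolated.

If $\varphi$ has the eigenvalue $-1$, then $\varphi^2=1$, so $\varphi=-1$ and its age is $n/2>1$. Otherwise $\varphi$ has a pair of non-real conjugate eigenvalues. This is clear if $G$ contains a non-trivial torus. If not, the linear part of $G$ is a non-zero vector space. Its dual embeds equivariantly in $H^1(T,\sO)$, because $\sO(G)=\bC$. So its eigenvalues are conjugates of eigenvalues on ${\rm Lie}\,T$. The pair contributes 1 to the age, and $n\ge3$, so again the age exceeds 1. The Reid--Tai criterion gives the assertion.

\vskip.2cm\noindent
(2) Let $\Theta$ be a linear combination of the $\xi_i$, and let $F$ be a prime divisor over $\bar G$ whose centre meets $G$. We claim that $\Theta-\eps F$ is not pseudo-effective for any $\eps>0$.

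Otherwise, for $A_0$ ample on $\bar G$, the class $A_0+t\Theta$ contains an effective $\bQ$-divisor with multiplicity $\gtrsim t$ at a point of $G$. By translation this holds at every point of $G$. By (5.1.1) we get $\wid(A+tL)\gtrsim t$. But (1.4) and (3.1.1) give $\wid(A+tL)\lesssim t^{\nu/n}$.

\vskip.2cm\noindent
(3) Take a smooth $\Gamma$-equivariant projective model $W$ of $G$ with morphisms $\mu:W\to\bar G$ and $f:W\to X$. Let $\Omega$ be an invariant volume form on $G$ and $R_f$ the ramification divisor. Then
$$D=R_f-{\rm div}\,\Omega\sim f^*L$$
is nef. The part of $\mu_*D$ which meets $G$ is effective. By (5.1.1) it is numerically a combination of the $\xi_i$, so it vanishes by (2). By the negativity lemma, $\mu^*\mu_*D-D$ is effective. By (2) again, none of its components meets $\mu^{-1}(G)$. Thus $D=0$ over $G$.

For large $c$ the class $cD-L_0$ is pseudo-effective, and it is at most a combination of the $\xi_i$. If it is negative on a curve, then it has positive asymptotic multiplicity along that curve \cite[2.8]{ELMNP}. By (2) it is therefore non-negative on all curves meeting $\mu^{-1}(G)$. Moreover $L_0$ is positive on every curve in $\bar G$ which meets $G$. To see this, take a very general translate and use (5.1.1) and stability. So no curve contracted by $f$ maps onto a curve meeting $G$.

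Hence a connected component of a fibre of $f$ which meets $\mu^{-1}(G)$ is mapped to a point by $\mu$. We obtain an open set $X_0\subset X$ and a proper birational morphism $X_0\to G/\Gamma$. It is crepant, because $D=0$ over $G$. Since $G/\Gamma$ is terminal and $\bQ$-factorial, it is an isomorphism. So $G/\Gamma$ is smooth. By (1), $\Gamma$ consists of translations. Thus $X_0$ is a commutative group and $q(X)=\dim T=n-\nu$. \qed

\begin{theorem} Let $X$ be a projective manifold with $-K_X$ nef. Let $A$ be ample and $\alpha=\alpha_{\min}(-K_X)$. Then
$$t^\alpha\lesssim\eps(A-tK_X,x)\lesssim t^\alpha$$
at a very general point, and one of the following holds.
\begin{enumerate}
\item $\alpha=0$, and the nef reduction of $-K_X$ has positive dimensional fibres.
\item $\alpha=1$, and $-K_X$ is big.
\item $\alpha=\frac12$, and $X$ is covered by subvarieties $V$ such that $-K_X|V$ is stable and $\dim V=2\nu(V)$.
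\item $X$ is covered by subvarieties $V$ of slope $\alpha$ such that $-K_X|V$ is stable and $V$ is birational to a quotient $G/\Gamma$ as in Theorem 2.1.
\end{enumerate}
\end{theorem}

\proof The lower bound follows from (1.2)(1), applied to $t^{-\alpha}(A-tK_X)$. The upper bound follows by restricting to a moving subvariety of slope $\alpha$. The cases $\alpha=0$ and $\alpha=1$ are clear.

Let $0<\alpha<1$. Among the covering families of slope $\alpha$ choose one whose members have least dimension, and let $V$ be a very general member. Then $L=-K_X|V$ is stable. On the normalisation $V'$ put $\gamma=L^{\nu(V)}\cdot A^{\dim V-\nu(V)-1}$. By (1.5), or trivially if $V=X$,
$$K_{V'}\cdot\gamma=K_X\cdot\gamma=0.$$
So Theorem 2.1 applies to a resolution of $V'$ and the pull-back of $A$. \qed

\begin{corollary} Let $X$ be a projective manifold of dimension $n\ge3$ with $q(X)=0$ and $-K_X$ nef. Suppose that $\nu=\nu(-K_X)$ is prime to $n$. Then $\alpha=\alpha_{\min}(-K_X)<\nu/n$, and $X$ has a non-trivial rational fibration whose general fibres have slope $\alpha$.
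\end{corollary}

\proof By (6.1), $-K_X$ is not stable. No subvariety of dimension less than $n$ has slope $\nu/n$. So $\alpha<\nu/n$.

By Hwang and Keum \cite{HK03} there is $c_n>0$ with the following property. If $H$ is ample and $\eps(H,x)^n<c_nH^n$ at a very general point, then $X$ has a rational fibration whose general fibre $F$ has positive dimension and satisfies $H^{\dim F}\cdot F=\eps(H,x)^{\dim F}$. By (6.2) this applies to $H=A-tK_X$ for large $t$. It gives $t^{\nu(F)}\lesssim t^{\alpha\dim F}$, so $F$ has slope $\alpha$. \qed

\begin{example} {\rm (1) The blow-up of $\bP_2$ in nine very general points has stable anticanonical bundle, with $n=2\nu$.

(2) Let $T$ be a simple abelian variety of dimension $n-1$, and let $N\in{\rm Pic}^0(T)$ be non-torsion. Then $X=\bP(\sO\oplus N)$ has $-K_X$ nef with $\nu=1$. A moving curve of degree 0 would be a complete curve in the $\bG_m$-extension of $T$ defined by $N$. It would generate an abelian subvariety isogenous to $T$, and then $N$ would be torsion. So $-K_X$ is stable, and the second case of (6.1) occurs in every dimension $n\geq 3$.

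(3) Case (4) of (6.2) is needed even for rationally connected manifolds. Let $S_1,S_2$ be relatively minimal non-isotrivial rational elliptic surfaces with sections. Put $Y=S_1\times S_2$ and $Q=-K_Y$. The space $H^1(S_i,-K_{S_i})$ has dimension 1 and restricts non-trivially to a general fibre. So by the K\"unneth formula, a general extension
$$0\to Q\to\sG\to\sO_Y\to0$$
is non-split on both factors of a general fibre $C_1\times C_2$ of $Y\to\bP_1\times\bP_1$.

Let $X$ be the bundle of rank 1 quotients of $\sG$. It is a rational fivefold, and $-K_X=\sO(2)$ is nef. Over $C_1\times C_2$ we find a threefold of slope $\frac13$. A moving curve of degree 0 would be a complete curve in the corresponding $\bG_a$-extension of a very general $C_1\times C_2$. But $C_1$ and $C_2$ are not isogenous, so this extension splits over no non-zero abelian subvariety. Hence $0<\alpha_{\min}(-K_X)\le\frac13$.}
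\end{example}

\begin{thebibliography}{LMPTX}

\bibitem[8aut]{8aut} T.~Bauer, F.~Campana, T.~Eckl, S.~Kebekus, T.~Peternell, S.~Rams, T.~Szemberg, L.~Wotzlaw: \emph{A reduction map for nef line bundles.} Complex Geometry, Springer 2002, 27--36

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan: \emph{Existence of minimal models for varieties of log general type.} J.\ Amer.\ Math.\ Soc.\ 23 (2010), 405--468

\bibitem[BK08]{BK08} V.~Balaji, J.~Koll\'ar: \emph{Holonomy groups of stable vector bundles.} Publ.\ RIMS 44 (2008), 183--211

\bibitem[BP04]{BP04} T.~Bauer, T.~Peternell: \emph{Nef reduction and anticanonical bundles.} Asian J.\ Math.\ 8 (2004), 315--352

\bibitem[Br09]{Br09} M.~Brion: \emph{Anti-affine algebraic groups.} J.\ Algebra 321 (2009), 934--952

\bibitem[CaP26]{CaP26} J.~Cao, M.~P\u aun: \emph{Jet estimates and canonical non-vanishing -- a survey.} arXiv:2612.21064

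\bibitem[CH17]{CH17} J.~Cao, A.~H\"oring: \emph{Manifolds with nef anticanonical bundle.} J.\ reine angew.\ Math.\ 724 (2017), 203--244

\bibitem[CH19]{CH19} J.~Cao, A.~H\"oring: \emph{A decomposition theorem for projective manifolds with nef anticanonical bundle.} J.\ Algebraic Geom.\ 28 (2019), 567--597

\bibitem[CP19]{CP19} F.~Campana, M.~P\u aun: \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles.} Publ.\ Math.\ IH\'ES 129 (2019), 1--49

\bibitem[EKL95]{EKL95} L.~Ein, O.~K\"uchle, R.~Lazarsfeld: \emph{Local positivity of ample line bundles.} J.\ Differential Geom.\ 42 (1995), 193--219

\bibitem[ELMNP]{ELMNP} L.~Ein, R.~Lazarsfeld, M.~Musta\c t\u a, M.~Nakamaye, M.~Popa: \emph{Asymptotic invariants of base loci.} Ann.\ Inst.\ Fourier 56 (2006), 1701--1734

\bibitem[GKKP]{GKKP} D.~Greb, S.~Kebekus, S.~Kov\'acs, T.~Peternell: \emph{Differential forms on log canonical spaces.} Publ.\ Math.\ IH\'ES 114 (2011), 87--169

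\bibitem[HK03]{HK03} J.-M.~Hwang, J.~Keum: \emph{Seshadri-exceptional foliations.} Math.\ Ann.\ 325 (2003), 287--297

\bibitem[HP19]{HP19} A.~H\"oring, T.~Peternell: \emph{Algebraic integrability of foliations with numerically trivial canonical bundle.} Invent.\ Math.\ 216 (2019), 395--419

\bibitem[Jo78]{Jo78} J.-P.~Jouanolou: \emph{Hypersurfaces solutions d'une \'equation de Pfaff analytique.} Math.\ Ann.\ 232 (1978), 239--245

\bibitem[La04a]{La04a} A.~Langer: \emph{Semistable sheaves in positive characteristic.} Ann.\ of Math.\ 159 (2004), 251--276

\bibitem[La04b]{La04b} A.~Langer: \emph{Moduli spaces of sheaves in mixed characteristic.} Duke Math.\ J.\ 124 (2004), 571--586

\bibitem[Laz04]{Laz04} R.~Lazarsfeld: \emph{Positivity in algebraic geometry I, II.} Springer 2004

\bibitem[LMPTX]{LMPTX} V.~Lazi\'c, S.~Matsumura, T.~Peternell, N.~Tsakanikas, Z.~Xie: \emph{The Nonvanishing problem for varieties with nef anticanonical bundle.} arXiv:2202.13814

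\bibitem[Mu83]{Mu83} D.~Mumford: \emph{Towards an enumerative geometry of the moduli space of curves.} Arithmetic and Geometry II, Birkh\"auser 1983, 271--328

\bibitem[Na04]{Na04} N.~Nakayama: \emph{Zariski-decomposition and abundance.} MSJ Memoirs 14, 2004

\bibitem[OA26a]{OA26a} OpenAI: \emph{Log abundance in characteristic zero.} Preprint 2026, github.com/openai/math

\bibitem[OA26b]{OA26b} OpenAI: \emph{Anticanonical nonvanishing from smooth semipositivity.} Preprint 2026, github.com/openai/math

\bibitem[We55]{We55} A.~Weil: \emph{On algebraic groups of transformations.} Amer.\ J.\ Math.\ 77 (1955), 355--391

\bibitem[Xi20]{Xi20} Z.~Xie: \emph{Rationally connected threefolds with nef and bad anticanonical divisor.} arXiv:2006.08234

\bibitem[Xi23]{Xi23} Z.~Xie: \emph{Rationally connected threefolds with nef and bad anticanonical divisor, II.} arXiv:2301.09466

\end{thebibliography}
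\end{document}
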